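\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,geometry}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\In}{\subseteq}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\runin}[1]{\smallskip\noindent\textbf{#1}}

\title[Random Steiner systems]{Decompositions of random Steiner systems into perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
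A Steiner system is called resolvable if its blocks can be partitioned into perfect matchings. We prove that almost all Steiner triple systems of order $n\equiv 3\pmod 6$ are resolvable, which confirms a conjecture of Ferber and Kwan (from 2020). More generally, for fixed $2\le t<k<2t$, all but an $e^{-\Omega(n^t)}$ proportion of the Steiner systems $S(t,k,n)$ have the smallest chromatic index that their number of blocks permits.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Steiner system} $S(t,k,n)$ is a set $H$ of $k$-subsets (the \emph{blocks}) of a set of $n$ \emph{points}, such that every $t$-set of points lies in exactly one block. An $S(2,3,n)$ is a \emph{Steiner triple system}. A \emph{matching} is a set of pairwise disjoint blocks, and it is \emph{perfect} if it covers all points. We call $H$ \emph{resolvable} if it can be partitioned into perfect matchings.

This paper is concerned with the question of whether a typical Steiner system is resolvable. The subject goes back to Kirkman's schoolgirl problem of 1850, which asks for a resolvable triple system of order $15$. Ray-Chaudhuri and Wilson~\cite{RW} constructed resolvable triple systems of every order $n\equiv 3\pmod 6$, and Keevash~\cite{Kee2} obtained resolvable systems for all $t$ and $k$ and all large $n$ satisfying the relevant divisibility conditions.

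In these results, the system is built together with its resolution. A system which is given in advance may behave very differently. For instance, Bryant and Horsley~\cite{BH} found infinitely many triple systems of order $n\equiv 3\pmod 6$ without any perfect matching. It has been expected that such examples are exceptional.

\subsection{Resolvability of random Steiner systems}

For fixed $t$ and $k$, we call $n$ \emph{admissible} if $\binom{k-i}{t-i}$ divides $\binom{n-i}{t-i}$ for all $0\le i<t$. Keevash~\cite{Kee1} proved that an $S(t,k,n)$ exists for all large admissible~$n$. A \emph{random} $S(t,k,n)$ is one chosen uniformly among all those with point set $\{1,\dots,n\}$.

\begin{conj}[Ferber and Kwan, \cite{FK}]\label{conj:FK}
If $n\equiv 3\pmod 6$, then a random Steiner triple system of order $n$ is resolvable with probability tending to $1$ as $n\to\infty$.
\end{conj}

A resolution consists of $(n-1)/2$ perfect matchings. Kwan~\cite{Kwan} proved that one perfect matching exists with high probability, and Morris~\cite{Morris} found $\Omega(n)$ disjoint ones. Ferber and Kwan~\cite{FK} increased this to $(1/2-o(1))n$. As far as we know, this is the strongest previous result towards Conjecture~\ref{conj:FK}.

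The question makes sense for all admissible $n$ if it is phrased in terms of the \emph{chromatic index} $\chi'(H)$, the least number of matchings into which $H$ can be partitioned. A matching has at most $\lfloor n/k\rfloor$ blocks, so
\[
\chi'(H)\ge \chi_0(H):=\left\lceil \frac{|H|}{\lfloor n/k\rfloor}\right\rceil .
\]
If $k\mid n$, then equality means that $H$ is resolvable. A theorem of Pippenger and Spencer~\cite{PS} gives $\chi'(H)=(1+o(1))\chi_0(H)$ for fixed $k>t\ge2$. Meszka, Nedela and Rosa~\cite{MNR} conjectured that $\chi'(H)\le\chi_0(H)+2$ for every triple system of order $n\ne7$.

Our main result determines the chromatic index of almost all systems with $k<2t$. The case $t=2$, $k=3$ implies Conjecture~\ref{conj:FK}.

\begin{theorem}\label{thm:main}
For all integers $2\le t<k<2t$ there is $c>0$ such that the following holds for all sufficiently large admissible $n$. With probability at least $1-e^{-cn^t}$, a random Steiner system $H$ with parameters $S(t,k,n)$ satisfies $\chi'(H)=\chi_0(H)$. In particular, if $k\mid n$, then $H$ is resolvable with at least this probability.
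\end{theorem}

Thus almost all triple systems of order $n\equiv1\pmod 6$ have chromatic index $(n+1)/2$, and almost all Steiner quadruple systems $S(3,4,n)$ with $n\equiv4,8\pmod{12}$ are resolvable. We are not aware of any earlier result on the resolvability of random systems with $t\ge3$. For triple systems, the exponent $cn^2$ cannot be replaced by $cn^2\log n$. Indeed, Bryant, Colbourn, Horsley and Wanless~\cite{BCHW} constructed $n^{(1/6+o(1))n^2}$ non-resolvable systems for $n\equiv15\pmod{18}$.

We deduce Theorem~\ref{thm:main} from a deterministic criterion. A \emph{$2$-$(n,k,\lambda)$ design} is a set of $k$-subsets of an $n$-set $V$ such that every pair of points lies in exactly $\lambda$ of them. Each point then lies in $d:=\lambda(n-1)/(k-1)$ blocks. Every Steiner system with $t\ge2$ is such a design.

\begin{defin}\label{def:switch}
Let $H$ be a $2$-$(n,k,\lambda)$ design and let $x,y$ be distinct points. An \emph{$(x,y)$-switcher} with \emph{interior} $I\In V\sm\{x,y\}$ is a pair of matchings $R_x,R_y\In H$ with no common block, which cover precisely $I\cup\{x\}$ and $I\cup\{y\}$, respectively.

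We call $H$ \emph{$(\alpha,s)$-switchable} if the following holds for all distinct $x,y\in V$, all $W\In V$ with $|W|\le\alpha n$, and all $F\In H$ with maximum degree at most $\alpha d$: there is an $(x,y)$-switcher in $H\sm F$ whose interior has at most $s$ points and avoids~$W$.
\end{defin}

\begin{theorem}\label{thm:det}
For all integers $k\ge3$, $s\ge1$ and all $\alpha>0$ there is $n_0$ such that, for all $n\ge n_0$ and all $\lambda\ge 1$, every $(\alpha,s)$-switchable $2$-$(n,k,\lambda)$ design $H$ satisfies $\chi'(H)=\chi_0(H)$.
\end{theorem}

The assumption $k<2t$ is used only to show that random systems are switchable. For $k\ge2t$, a first moment heuristic suggests that most pairs of points have no switcher of bounded size. It remains to be decided whether Theorem~\ref{thm:main} holds in that range, the first case being $S(2,4,n)$.

\subsection{Related problems}

The analogue of Conjecture~\ref{conj:FK} for Latin squares was proved by Bowtell and Montgomery~\cite{BM}, who showed that almost every Latin square can be decomposed into transversals. This is the closest earlier work. They too correct an approximate solution by exchanging vertices between pairs of matchings. We organise these exchanges differently, and we obtain the necessary properties of the random object by a different method.

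For dense hypergraphs, Baranyai~\cite{Bar} proved that the complete $k$-uniform hypergraph on $n$ vertices decomposes into perfect matchings if $k\mid n$. Recently, Cheng, Glock and Lane~\cite{CGL} extended this to large regular hypergraphs of minimum codegree at least $(1/2+o(1))n$. Steiner systems are much sparser, as they contain only an $O(1/n)$ proportion of all $k$-sets.

Our approach originates in the work of Glock, K\"uhn, Montgomery and Osthus~\cite{GKMO}, who decomposed every large optimally edge-coloured complete graph into isomorphic rainbow spanning trees. We explain the connection in Section~\ref{sec:design}.

\section{Notation}

Let $H$ be a $2$-$(n,k,\lambda)$ design on $V$ with degree $d$. We will often use that
\[
n/k\le d\le n^{k-1}\qquad\text{and}\qquad \lambda n\le kd .
\]
Given a set $C$ of \emph{colours}, a \emph{slot} is a pair $(c,x)\in C\times V$, and an \emph{item} is a block or a slot. We write $\Gamma:=H\cup(C\times V)$ for the set of items. For $c\in C$ and $B\in H$, the set
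\[
Q(c,B):=\{B\}\cup(\{c\}\times B)
\]
is a \emph{tile}. A set of items is \emph{tileable} if it can be partitioned into tiles. Using the tile $Q(c,B)$ means giving $B$ the colour $c$. So if a tileable set contains all of $H$, then $\chi'(H)\le|C|$.

We identify sets with their indicator vectors, and an item with the corresponding unit vector. A vector $f\in\bR^\Gamma$ is \emph{balanced} if
\[
\sum_{B\in H:\,x\in B}f(B)=\sum_{c\in C}f(c,x)\qquad\text{for all }x\in V.
\]
A vector $f\in\bZ^\Gamma$ is \emph{divisible} if it is balanced and $k\mid\sum_{x\in V}f(c,x)$ for all $c\in C$. The divisible vectors form a group, which contains all tiles.

A block \emph{touches} its points, and the slot $(c,x)$ touches $c$ and $x$. A set of items is \emph{$\theta$-bounded} if each point is touched by at most $\theta d$ of its members, and each colour by at most $\theta n$ of them.

We write $\Delta^c$ for the maximum codegree of a hypergraph, $[m]:=\{1,\dots,m\}$ and $a^+:=\max\{a,0\}$. The expression $a=b\pm c$ means $|a-b|\le c$, and $a\ll b$ means that $a$ is sufficiently small in terms of $b$. Logarithms are natural. Constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$, $t$ and~$s$.

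\section{Proof sketch}

Suppose for simplicity that $k\mid n$ and $|C|=d$, so that our aim is to tile $\Gamma$. The proof of Theorem~\ref{thm:det} has the following steps.
\begin{enumerate}
\item Set aside a sparse random reservoir $X$ of blocks and slots.
\item Build an absorber $A$ such that $A\cup L$ is tileable for every divisible $L\In X$.
\item Tile almost all of the remaining items by means of a hypergraph matching.
\item Cover the remaining non-reservoir items, using items from the reservoir.
\item Absorb the unused part of the reservoir.
\end{enumerate}
This outline follows the proofs of the existence of designs by Delcourt and Postle~\cite{DP} and Keevash~\cite{Kee3}. Most of the work lies in Step~(2).

\subsection{Designing absorbers}\label{sec:design}

The reservoir has a global part (its blocks) and a local part for each colour (its slots of that colour). Nested reservoirs of this kind were used in~\cite{GKMO}, together with the following idea. Every tree takes exactly one edge from each class of the given edge-colouring, so the \emph{number} of leftover edges in each class is known in advance. Edges of the same class can be made interchangeable. Hence one sparse `robustly matchable' graph per class suffices to distribute any leftover among the trees.

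\runin{One robustly matchable graph for each point.}
In our setting, the points play the role of these classes, since every perfect matching covers each point exactly once. We first trade each leftover block for $k$ slots. The resulting signed sum of slots then has total weight zero at each point $x$, whatever the leftover was. We would like to cancel it by moving weight between the slots at $x$, along the edges of a robustly matchable graph.

\runin{Reduction modulo $k$.}
The obstacle is that two slots $(c,x)$ and $(c',x)$ are not interchangeable, because the number of points covered by a matching is a multiple of $k$. We can only move weight in multiples of $k$. So we first make every entry divisible by $k$. Modulo $k$, the leftover is a circulation in a sparse bipartite graph between $C$ and $V$. We remove it with a family of cycles in which no edge is used often. As we work modulo $k$, the coefficients of these cycles stay bounded. A reduction modulo a constant plays a similar role in~\cite{Kee3}.

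\runin{From signed sums to tilings.}
So far, every possible leftover has been written as a signed sum of small divisible vectors from one sparse family. We represent each occurrence of an item in these vectors by a private set of items, called a token. (Tokens are analogues of the anti-edges and fake edges in~\cite{DP}.) A signed sum then tells us how to partition the tokens into small divisible sets, and each such set has its own absorber made from switchers.

\subsection{Switchers in random systems}
An entropy argument shows that a random system meets any fixed dense family of $k$-sets in many blocks, except with probability $e^{-\Omega(n^t)}$. By the container method, every family without a suitable switcher is disjoint from one of only $e^{o(n^t)}$ dense families. A union bound then shows that random systems are switchable. The idea of studying random designs through precise counting estimates is due to Kwan~\cite{Kwan}.

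\section{Tools}

\subsection{Hypergraph matchings}
We use the following result of Ehard, Glock and Joos. It is the case $\delta=1/2$ of Theorem~1.2 in~\cite{EGJ}. For a weight function $w$ and a set $\cM$ of edges, $w(\cM)$ denotes the total weight of~$\cM$.

\begin{theorem}[\cite{EGJ}]\label{thm:EGJ}
Let $r\ge2$, let $\eps:=1/(100r^2)$ and let $\Delta$ be sufficiently large. Let $\cK$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, with $\Delta^c(\cK)\le\Delta^{1/2}$, and with at most $\exp(\Delta^{\eps^2})$ edges. Suppose we are given at most $\exp(\Delta^{\eps^2})$ functions $w\colon E(\cK)\to\bR_{\ge0}$, each satisfying $w(E(\cK))\ge\Delta^{3/2}\max w$. Then $\cK$ has a matching $\cM$ with $w(\cM)=(1\pm\Delta^{-\eps})w(E(\cK))/\Delta$ for each of these functions.
\end{theorem}

\subsection{Robustly matchable bipartite graphs}
These graphs were introduced by Montgomery.

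\begin{lemma}[{\cite[Lemma~10.7]{Mont}}]\label{lem:rmbg}
For all large $m$, there is a bipartite graph with maximum degree at most $100$ and vertex classes $U_1$ and $U_2\cup U_3$, where $|U_1|=3m$ and $U_2,U_3$ are disjoint sets of size $2m$, with the following property. For every $U'\In U_2$ of size $m$, there is a perfect matching between $U_1$ and $U'\cup U_3$.
\end{lemma}

We need a signed version.

\begin{cor}\label{cor:route}
Let $m$ be large and let $U_0\In U$ with $|U_0|\le m$ and $|U|=7m$. There is a graph on $U$ with maximum degree at most $100$ such that the following holds for all integers $\mu\ge1$. Every $g\in\bZ^{U_0}$ with sum zero and $\|g\|_\infty\le\mu$ is an integer combination of the vectors $u-u'$, one for each edge $uu'$, with coefficients of absolute value at most $\mu$.
\end{cor}

\begin{proof}
Place the graph from Lemma~\ref{lem:rmbg} on $U$ so that $U_0\In U_2$. For each edge $uu'$, let $u'$ be the end in $U_1$.

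First let $\mu=1$. Then $g=P-N$ for disjoint sets $P,N\In U_0$ of equal size. Choose $P_0\In U_2\sm(P\cup N)$ of size $m-|P|$. Sum the vectors $u-u'$ over a perfect matching between $U_1$ and $P\cup P_0\cup U_3$, and subtract the corresponding sum for $N\cup P_0\cup U_3$. The result is $g$.

In general, form a list in which each $u$ with $g(u)>0$ appears in $g(u)$ consecutive positions, and form a second list in the same way for $-g$. The two lists have equal length. Grouping positions by their residue modulo $\mu$ expresses $g$ as a sum of $\mu$ vectors with sum zero and entries in $\{0,\pm1\}$. Now apply the first case to each of them.
\end{proof}

\subsection{Cycles with low congestion}
Let $Y\In C\times V$, viewed as a bipartite graph. For a closed walk $O$, let $f_O$ be the vector obtained by adding $(c,x)$ for each step from $c$ to $x$, and subtracting it for each step from $x$ to $c$. The entries of $f_O$ sum to zero at every vertex. The next lemma is a form of the decongestion lemma of Freedman and Hastings~\cite{FH}, and we reproduce their short argument.

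\begin{lemma}\label{lem:cycles}
Let $n$ be large in terms of $k$, and suppose that $Y$ has at most $n^k$ vertices. There is a family of cycles in $Y$, with each edge in at most $\log^3n$ of them, such that the following holds. Every $g\in\bZ^Y$ whose sum at each vertex is divisible by $k$ is congruent modulo $k$ to an integer combination of the vectors $f_O$ of these cycles.
\end{lemma}

\begin{proof}
We delete the edges of $Y$ gradually. As long as some vertex has degree $1$, delete its edge. Suppose that edges remain and no vertex has degree $1$. A \emph{thread} is a path, possibly closed, whose inner vertices have degree $2$. A component with at least one edge is either a cycle or a subdivision of a multigraph of minimum degree at least $3$. Such a multigraph has a cycle of length $O(\log n)$. So in both cases there is a cycle $O$ consisting of $O(\log n)$ threads. Add $O$ to the family, delete one of these threads chosen uniformly at random, and continue.

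Work modulo $k$, and suppose that $g$ is supported on the current graph. Then $g$ vanishes on pendant edges and alternates in sign along threads. Hence we can subtract a multiple of $f_O$ to make it vanish on the deleted thread. By induction, $g$ is a combination of the recorded cycles.

Each time an edge lies in a recorded cycle, it is deleted with probability $\Omega(1/\log n)$. So it lies in more than $\log^3n$ cycles with probability $e^{-\Omega(\log^2n)}$, and a union bound completes the proof.
\end{proof}

\subsection{Probabilistic and counting tools}
We use Chernoff's bounds in their standard forms (see~\cite{JLR}). We also use McDiarmid's inequality~\cite{McD}: if changing the $i$th of several independent variables changes a function of them by at most $c_i$, then this function deviates from its mean by at least $a$ with probability at most $2\exp(-2a^2/\sum_i c_i^2)$.

The number of Steiner systems was estimated by Keevash.

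\begin{theorem}[\cite{Kee1,KeeC}]\label{thm:count}
Fix $k>t\ge2$. For admissible $n\to\infty$, the number of Steiner systems $S(t,k,n)$ on $[n]$ is
\[
\left((1+o(1))\binom{n-t}{k-t}e^{1-\binom kt}\right)^{\binom nt/\binom kt}.
\]
\end{theorem}

Finally, we need the container lemma of Balogh, Morris and Samotij (see also Saxton and Thomason~\cite{ST}). Here $\Delta_j(\cK)$ is the largest number of edges of $\cK$ which contain a given set of $j$ vertices.

\begin{theorem}[{\cite[Proposition~3.1]{BMS}}]\label{thm:cont}
For all $r\in\mathbb N$ and $K>0$ there is $\delta>0$ such that the following holds. Let $\tau\in(0,1)$, and let $\cK$ be an $r$-uniform hypergraph with $v$ vertices and $e>0$ edges such that $\Delta_j(\cK)\le K\tau^{j-1}e/v$ for all $j\in[r]$. Then one can assign to every $S\In V(\cK)$ with $|S|\le r\lceil\tau v\rceil$ a set $f(S)\In V(\cK)$ with $|f(S)|\le(1-\delta)v$, such that every independent set of $\cK$ is contained in $S\cup f(S)$ for some such~$S$.
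\end{theorem}

\section{Proof}

\subsection{Switchers in random systems}

We begin by showing that a random system is very unlikely to avoid a given dense family of $k$-sets. The proof adapts the entropy method of Linial and Luria~\cite{LL,Luria}.

\begin{lemma}\label{lem:disc}
Fix $k>t\ge2$ and $\delta\in(0,1)$, and let $n$ be large and admissible. Let $\cT$ be a family of at least $\delta\binom nk$ $k$-subsets of $[n]$, and let $H$ be a random $S(t,k,n)$. Then
\[
\mathbb P\big(|H\cap\cT|\le\delta|H|/4\big)\le e^{-\delta|H|/4}.
\]
\end{lemma}

\begin{proof}
Let $b:=\binom kt$, $N:=\binom nt$ and $D:=\binom{n-t}{k-t}$, so that $|H|=N/b$. Define a $b$-uniform multihypergraph $\cA$ whose vertices are the $t$-subsets of $[n]$. For every $k$-set $B$, it contains the edge $\binom Bt$ once if $B\in\cT$, and twice otherwise. Then $\cA$ has average degree at most $(2-\delta)D$, and $\Delta^c(\cA)=O(D/n)$. Its number of perfect matchings is
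\[
\Phi=\sum_H2^{|H|-|H\cap\cT|},
\]
where the sum is over all systems $S(t,k,n)$ on $[n]$.

Let $M$ be a uniformly random perfect matching of $\cA$, and let $M_T$ be its edge containing the vertex $T$. Give the vertices independent uniform labels in $[0,1]$, and reveal the edges $M_T$ in decreasing order of the label of $T$. Call $T$ \emph{first} if it has the largest label in $M_T$. If $T$ is not first, then $M_T$ is already known when we reach $T$. Otherwise, $M_T$ is one of the $N_T$ edges at $T$ which avoid all edges revealed so far. As $M$ has entropy $\log\Phi$, the chain rule gives
\[
\log\Phi\le\sum_T\mathbb E\big(\mathbf 1_{\{T\text{ first}\}}\log N_T\big).
\]

Fix $M$. Call an edge of $\cA$ \emph{exceptional} if it shares at least two vertices with some edge of $M$, and let $x_T$ be the number of exceptional edges at $T$. Then $\sum_Tx_T=O(ND/n)$. Given that $T$ has label $z$, it is first with probability $z^{b-1}$. A non-exceptional edge at $T$ meets $b-1$ edges of $M$ other than $M_T$, and it is counted by $N_T$ only if all their vertices have labels below $z$. So, given also that $T$ is first, the expectation of $N_T$ is at most $d_\cA(T)z^{b(b-1)}+x_T$. We apply Jensen's inequality to this expectation, and then to the average over $T$. This yields
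\begin{align*}
\log\Phi&\le N\int_0^1z^{b-1}\log\big((2-\delta)Dz^{b(b-1)}+O(D/n)\big)\,dz\\
&=\frac Nb\Big(\log\big((2-\delta)D\big)-(b-1)+o(1)\Big).
\end{align*}
Together with Theorem~\ref{thm:count}, this shows that $\mathbb E(2^{-|H\cap\cT|})\le(1-\delta/2+o(1))^{|H|}$. By Markov's inequality, the probability in the statement is at most $2^{\delta|H|/4}e^{-(\delta/2-o(1))|H|}\le e^{-\delta|H|/4}$.
\end{proof}

\begin{lemma}\label{lem:random}
For all $2\le t<k<2t$ there are $\alpha,c>0$ and $s\in\mathbb N$ such that, for all large admissible $n$, a random $S(t,k,n)$ is $(\alpha,s)$-switchable with probability at least $1-e^{-cn^t}$.
\end{lemma}

\begin{proof}
Fix a $k$-regular bipartite graph $G$ of girth at least $2t+4$. (Take the bipartite double cover of a $k$-regular graph of large girth~\cite{ES}.) Fix an edge $uv$ of $G$. Let
\[
E_0:=E(G)\sm\{uv\},\qquad J_0:=V(G)\sm\{u,v\},\qquad s:=|E_0|,\qquad r:=|J_0|.
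\]
For $w\in V(G)$, let $E_w$ be the set of edges of $E_0$ at $w$.

Let $V:=[n]$. Given distinct $x,y\in V$ and an injection $\phi\colon E_0\to V\sm\{x,y\}$, define
\[
B_u:=\phi(E_u)\cup\{x\},\qquad B_v:=\phi(E_v)\cup\{y\},\qquad B_w:=\phi(E_w)\quad\text{for }w\in J_0.
\]
These are distinct $k$-sets. If they are all blocks, then the two vertex classes of $G$ give an $(x,y)$-switcher with interior $\phi(E_0)$.

Let $d=\binom{n-1}{t-1}/\binom{k-1}{t-1}$ be the degree of an $S(t,k,n)$. A \emph{frame} is a tuple $(x,y,W,L_x,L_y)$ with the following properties:
\begin{itemize}
\item $x,y\in V$ are distinct, and $W\In V$ satisfies $|W|\le n/(10k)$;
\item each of $L_x$, $L_y$ is a family of at least $d/2$ subsets of $V\sm(W\cup\{x,y\})$ of size $k-1$;
\item no $(t-1)$-set lies in two members of $L_x$, or in two members of $L_y$.
\end{itemize}
By the last property, any $i$ points lie in at most $n^{(t-1-i)^+}$ members of $L_x$, and similarly for $L_y$. In particular, there are $\exp(O(n^{t-1}\log n))$ frames.

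For each frame, define an $r$-uniform hypergraph $\cK$ whose vertices are the $k$-subsets of $V$. Its edges are the sets $\{B_w:w\in J_0\}$ arising from injections $\phi\colon E_0\to V\sm(W\cup\{x,y\})$ with $\phi(E_u)\in L_x$ and $\phi(E_v)\in L_y$. Each member of $L_x$ meets only $O(n^{t-2})$ members of $L_y$. So the number of such injections is $\Omega(n^\ell)$, where $\ell:=s-2(k-1)+2(t-1)$. An edge of $\cK$ determines $\phi(E_0)$, so it arises from at most $s!$ injections. Hence $e(\cK)=\Omega(n^\ell)$.

\smallskip
\noindent\emph{Claim: $\Delta_1(\cK)=O(n^{\ell-k})$, and $\Delta_j(\cK)=O(n^{\ell-k-(j-1)(k-t)-1})$ for $2\le j\le r$.}

\smallskip
\noindent\emph{Proof of claim:}
Fix $j$ vertices of $\cK$. There are $O(1)$ ways to choose the set $J\In J_0$ of size $j$ which corresponds to them, together with the values of $\phi$ on the edges meeting $J$. Let $e(J)$ be the number of edges of $G$ inside $J$. Let $a$ and $b$ be the numbers of neighbours of $u$ and $v$ in $J$, respectively. We have fixed $\phi$ on $a$ edges of $E_u$, on $b$ edges of $E_v$, and on $kj-e(J)-a-b$ other edges. So the number of extensions is $O(n^{\ell-kj+\sigma})$, where
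\[
\sigma:=e(J)+(a-t+1)^++(b-t+1)^+.
\]
If $j=1$, then $\sigma=0$, as required. For $j\ge2$, we have to show that $\sigma\le t(j-1)-1$.

Suppose first that $j\le2t+1$. Then $J\cup\{u,v\}$ induces a forest containing $uv$. So $e(J)+a+b\le j$ and $e(J)\le j-1$. Since $t\ge2$, it follows that
\[
\sigma\le e(J)+(a-1)^++(b-1)^+\le j-1\le t(j-1)-1.
\]
Now suppose that $j\ge2t+2$. As $a,b\le k-1\le2t-2$, we have $(a-t+1)^+\le a/2$ and $(b-t+1)^+\le b/2$. Also $2e(J)+a+b\le kj$. Hence $\sigma\le kj/2\le tj-j/2\le t(j-1)-1$. This proves the claim.

\smallskip
By the claim, we can apply Theorem~\ref{thm:cont} with $\tau:=n^{-(k-t)-1/r}$ and $K=O(1)$. The sets $S$ there have size $O(n^{t-1/r})$. Take the complements of the sets $S\cup f(S)$, over all frames. We obtain $\delta>0$, depending only on $k$ and $t$, and a collection $\mathfrak T$ of $e^{o(n^t)}$ families of $k$-sets with the following properties. Each family has size at least $\delta\binom nk$, and for every frame, every independent set of $\cK$ is disjoint from some $\cT\in\mathfrak T$.

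Let $\alpha:=\min\{\delta/4,1/(10k)\}$. Suppose that a system $H$ is not $(\alpha,s)$-switchable, as witnessed by $x,y,W,F$. Let $L_x$ consist of all $(k-1)$-sets $S\In V\sm(W\cup\{x,y\})$ with $S\cup\{x\}\in H\sm F$, and define $L_y$ analogously. Both have size at least $d-\alpha d-(\alpha n+1)\lambda\ge d/2$, so we have defined a frame. The set $H\sm F$ is independent in the corresponding hypergraph $\cK$, since otherwise it would contain a switcher whose interior avoids $W$. Thus some $\cT\in\mathfrak T$ satisfies
\[
|H\cap\cT|\le|F|\le\alpha|H|\le\delta|H|/4.
\]
The collection $\mathfrak T$ does not depend on $H$. So by Lemma~\ref{lem:disc}, this happens with probability at most $|\mathfrak T|e^{-\delta|H|/4}=e^{-\Omega(n^t)}$.
\end{proof}

\subsection{Greedy embedding lemma}

The rest of the paper is devoted to Theorem~\ref{thm:det}. We will deduce it from the following more flexible statement.

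\begin{theorem}\label{thm:tile}
Suppose $1/n\ll\xi\ll\alpha,1/k,1/s$, where $k\ge3$. Let $H$ be an $(\alpha,s)$-switchable $2$-$(n,k,\lambda)$ design, and let $d\le|C|\le(1+\xi)d$. If $Z_0\In\Gamma$ is $\xi$-bounded and $\Gamma\sm Z_0$ is divisible, then $\Gamma\sm Z_0$ is tileable.
\end{theorem}

Until Theorem~\ref{thm:tile} is proved, we keep its assumptions and set
\[
\eps:=\frac1{100(k+1)^2},\qquad \gamma:=n^{-\eps/3},\qquad p:=n^{-\eps/(7k)}.
\]
We use \emph{sparse} as an abbreviation for $p(\log n)^{O(1)}$-bounded.

\begin{fact}\label{fact:tiles}
Every item lies in at least $d$ and at most $(1+\xi)d$ tiles, and any two items lie in at most $\lambda$ common tiles. If $Z$ is $\theta$-bounded, then every item $\omega$ lies in at most $2k\theta d$ tiles which meet $Z\sm\{\omega\}$.
\end{fact}

Indeed, the last count is at most $k\theta d$ for a block, and at most $\theta d+\theta n\lambda$ for a slot.

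All our small structures will be found by procedures of the following kind.

\begin{defin}
A \emph{job} consists of a non-empty set of at most $2k^4$ points and colours, called its \emph{roots}, and a list of at most $2k^4$ steps. Initially, only the roots are \emph{in play}. A point or colour is \emph{new} if it is not yet in play. Each step is of one of the following types, and brings the points and colours it chooses into play.
\begin{enumerate}[label=\rm(S\arabic*)]
\item Choose a new point or a new colour.
\item For a specified point in play, choose a block through it whose other points are new.
\item For two specified distinct points $x,y$ in play, choose an $(x,y)$-switcher whose interior consists of at most $s$ new points.
\end{enumerate}
The \emph{output} of the job consists of all blocks chosen, and all slots $(c,x)$ such that $c$ and $x$ are in play at the end and are not both roots. A family of jobs is \emph{$\theta$-bounded} if each point is a root of at most $\theta d$ of them, and each colour is a root of at most $\theta n$ of them.
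\end{defin}

The next lemma is modelled on the greedy embedding argument in~\cite{GKMO}.

\begin{lemma}\label{lem:greedy}
Let $Z\In\Gamma$ be $2\xi$-bounded and let $p\le\theta\le\log^{-2}n$. Any $\theta$-bounded family of jobs can be carried out so that the outputs are disjoint from each other and from $Z$, and their union is $(\theta\log n)$-bounded. In particular, if the family is sparse, then so is this union.
\end{lemma}

\begin{proof}
Let $K=O(1)$ be an upper bound on the number of points and colours in play in any job. We carry out the jobs in turn, and write $U$ for the union of the outputs so far. Call a point \emph{heavy} if more than $\frac12\theta d\log n$ items of $U$ touch it, and call a colour heavy if more than $\frac12\theta n\log n$ items of $U$ touch it. We never bring a heavy point or colour into play, unless it is a root.

Each output has $O(1)$ items. Under our rule, a point is therefore always touched by at most $\frac12\theta d\log n+O(1)+O(\theta d)$ items of $U$, and the analogous bound holds for colours. So $U$ is always $(\theta\log n)$-bounded, and $Z\cup U$ is $3\xi$-bounded. There are at most $3\theta dn$ jobs. Hence there are only $O(n/\log n)$ heavy points and $O(d/\log n)$ heavy colours.

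Consider a step of the current job. Let $W$ be the set of points $y$ which are heavy, or in play, or satisfy $(c,y)\in Z\cup U$ for some colour $c$ in play. Then $|W|\le4K\xi n\le\alpha n$. Similarly, at most $4K\xi d$ colours $c$ are heavy, or in play, or satisfy $(c,x)\in Z\cup U$ for some point $x$ in play. We will avoid these points and colours, as well as the blocks in $F:=H\cap(Z\cup U)$.

This is clearly possible in (S1). In (S2), it excludes at most $3\xi d+\lambda|W|<d$ blocks. In (S3), it is possible because $H$ is $(\alpha,s)$-switchable and $F$ has maximum degree at most $3\xi d\le\alpha d$.

Finally, consider a slot $(c,x)$ in the output. Whichever of $c$ and $x$ came into play later was chosen so that $(c,x)\notin Z\cup U$. Thus the output avoids $Z\cup U$.
\end{proof}

\subsection{Local absorbers}

We now show that every small divisible set can be absorbed, and then construct the tokens mentioned in the sketch.

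\begin{lemma}\label{lem:local}
Let $G\In\Gamma$ be non-empty and divisible, with $|G|\le2k^3$. There is a job, whose roots are the points and colours touched by $G$, such that its output always contains a set $A_G$ for which both $A_G$ and $A_G\cup G$ are tileable.
\end{lemma}

\begin{proof}
Given distinct colours $c,c'$ and an $(x,y)$-switcher $(R_x,R_y)$ with interior $I$, we call
\[
F:=R_x\cup R_y\cup(\{c,c'\}\times I)
\]
a \emph{flip} for $c,c'$ and $x,y$. Colouring $R_x$ with $c$ and $R_y$ with $c'$ gives a tiling of $F\cup\{(c,x),(c',y)\}$. Exchanging the two colours gives a tiling of $F\cup\{(c',x),(c,y)\}$.

List the slots of $G$ as $(c_i,x_i)$ with $i\in[m]$. Since $G$ is balanced, we can choose blocks $B_i\in G$ such that the pairs $(B_i,x_i)$ run exactly once through all pairs $(B,x)$ with $x\in B\in G$. Let $\cP$ be the partition of $[m]$ into $k$-sets according to the value of $B_i$. Since $G$ is divisible, there is a second partition $\cP'$ of $[m]$ into $k$-sets, on each of which $c_i$ is constant.

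The job makes the following choices, which take at most $3|G|\le 2k^4$ steps.
\begin{itemize}
\item A new colour $e$, and a new colour $a_P$ for each $P\in\cP$. We write $a_i:=a_P$ for $i\in P$.
\item A block $\{y_i:i\in P\}$ of new points for each $P\in\cP$, and a block $\{z_i:i\in P\}$ of new points for each $P\in\cP'$.
\item For each $i\in[m]$, a flip $F_i$ for $a_i,c_i$ and $x_i,y_i$, and a flip $F_i'$ for $c_i,e$ and $y_i,z_i$, each with a new interior.
\end{itemize}
Let $A_G$ consist of these blocks and flips together with, for each $i\in[m]$, the six slots
\[
(a_i,x_i),\quad(a_i,y_i),\quad(c_i,y_i),\quad(c_i,z_i),\quad(e,y_i),\quad(e,z_i).
\]
All these items are distinct, belong to the output, and lie outside $G$. The two tilings are given in the following table.
\[
\begin{array}{l|c|c}
 & \text{tiling of }A_G & \text{tiling of }A_G\cup G\\ \hline
\text{colour of }B_i & \text{(absent)} & a_i\\
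\text{colour of the chosen block through }y_i & a_i & e\\
\text{colour of the chosen block through }z_i & e & c_i\\
\text{slots tiled together with }F_i & (a_i,x_i),\ (c_i,y_i) & (c_i,x_i),\ (a_i,y_i)\\
\text{slots tiled together with }F_i' & (c_i,z_i),\ (e,y_i) & (c_i,y_i),\ (e,z_i)
\end{array}
\]
In both cases, each of the six slots is used exactly once. In the second case, so is $(c_i,x_i)$.
\end{proof}

A \emph{positive token} for an item $\omega$ is a set $T$ of at most $k^2$ items such that $T-\omega$ is divisible. A \emph{negative token} for $\omega$ is defined in the same way, with $T+\omega$ in place of $T-\omega$.

\begin{lemma}\label{lem:token}
For every item $\omega$ there is a job, whose roots are the points and colours touched by $\omega$, such that its output always contains a token for $\omega$ of each sign.
\end{lemma}

\begin{proof}
A block can be extended to a tile by choosing a new colour, and a slot can be extended to a tile by a step of type (S2). In this way, choose a tile $Q\ni\omega$, and then a tile $Q_{\omega'}\ni\omega'$ for each $\omega'\in Q\sm\{\omega\}$. The set $Q\sm\{\omega\}$ is a negative token. The sets $Q_{\omega'}\sm\{\omega'\}$ are pairwise disjoint. As a vector, their union equals $\sum_{\omega'}Q_{\omega'}-Q+\omega$, so it is a positive token.
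\end{proof}

\subsection{Moves for the reservoir}

A \emph{move} is a non-zero divisible vector $f$ with $\|f\|_1\le2k$. The following lemma is the core of the absorption argument.

\begin{lemma}\label{lem:moves}
Let $X\In\Gamma$ be sparse. There are an integer $\mu=(\log n)^{O(1)}$ and a family $\cF$ of moves such that the following hold:
\begin{enumerate}[label=\rm(\roman*)]
\item the union of the supports of the moves is sparse, and each item lies in at most $\mu$ of these supports;
\item every divisible $L\In X$ can be written as $L=\sum_{f\in\cF}a_ff$ with integers $|a_f|\le\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The family $\cF$ consists of moves of three kinds.

\runin{Moves for blocks.}
For each block $B\in X$, consider the job which has the points of $B$ as roots and chooses a new colour $c_B$. By Lemma~\ref{lem:greedy}, we can make the sets $\{c_B\}\times B$ disjoint from each other and from $X$, with a sparse union. Add the tiles $Q(c_B,B)$ to $\cF$. Let $Y$ be the sparse set which consists of their slots and the slots of~$X$.

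\runin{Moves for cycles.}
Apply Lemma~\ref{lem:cycles} to $Y$. We split each of the resulting cycles $O=w_0w_1\dots w_{2\ell-1}$ into short closed walks. Take indices modulo $2\ell$. For $0<j<\ell$, the vertices $w_j$ and $w_{-j}$ are both points or both colours. Consider the job which has them as roots and chooses a new vertex $u_j$ of the other kind. Each vertex of degree $h$ in $Y$ lies on at most $h\log^3n$ cycles, so the family of all these jobs is sparse. By Lemma~\ref{lem:greedy}, we can make all the paths $P_j:=w_ju_jw_{-j}$, over all cycles, edge-disjoint from each other and from $Y$, with a sparse union.

Let $P_0$ and $P_\ell$ be the trivial paths at $w_0$ and $w_\ell$. For $0\le j<\ell$, let $O_j$ be the closed walk which steps from $w_j$ to $w_{j+1}$, follows $P_{j+1}$ to $w_{-j-1}$, steps to $w_{-j}$, and returns along $P_j$. It has length at most $6\le2k$, so $f_{O_j}$ is a move. Moreover,
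\begin{equation}\label{eq:ladder}
f_O=\sum_{j=0}^{\ell-1}f_{O_j}.
\end{equation}
Add all the $f_{O_j}$ to $\cF$. Each slot lies in the support of at most $\log^3n$ of them.

\runin{Moves for points.}
Choose $\theta=p(\log n)^{O(1)}$ with $\theta\ge p$ such that $Y$ is $\theta$-bounded, and let $m:=\lceil\theta d\rceil$. For each point $x$, let $Y_x$ be the set of slots of $Y$ at $x$, so $|Y_x|\le m$. Apply Lemma~\ref{lem:greedy} with $7m-|Y_x|$ jobs rooted at each $x$, each of which chooses one new colour. This extends every $Y_x$ to a set $U_x$ of $7m$ slots at $x$, such that $\bigcup_xU_x$ is sparse. Take the graph on $U_x$ given by Corollary~\ref{cor:route}, with $Y_x$ in the role of $U_0$. For each of its edges $\omega\omega'$, add $k(\omega-\omega')$ to $\cF$. This vector is a move, because $\omega$ and $\omega'$ are slots at the same point. Each slot lies in the support of at most $100$ of these moves.

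\smallskip
Thus (i) holds. To prove (ii), let $L\In X$ be divisible, and define
\[
g_1:=L-\sum_{B\in L\cap H}Q(c_B,B).
\]
This vector is divisible, is supported on $Y$, and has entries in $\{0,\pm1\}$. As it vanishes on blocks, its sum at every point is zero. Its sum at every colour is divisible by $k$. So by Lemma~\ref{lem:cycles}, there are integers $0\le a_O<k$ such that all entries of
\[
g_2:=g_1-\sum_Oa_Of_O
\]
are divisible by $k$. By~\eqref{eq:ladder}, the subtracted sum is a combination of moves for cycles, with coefficients less than $k$.

The vector $g_2/k$ is integral and supported on $Y$, and its entries have absolute value at most $2\log^3n$. Its sum at every point is still exactly zero. So we can apply Corollary~\ref{cor:route} at each point separately. This expresses $g_2$ as a combination of moves for points, with coefficients of absolute value at most $2\log^3n$.
\end{proof}

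\subsection{The absorber}

Next, we turn the signed sums from Lemma~\ref{lem:moves} into tilings.

\begin{lemma}\label{lem:absorber}
Let $X\In\Gamma\sm Z_0$ be sparse. There is a sparse set $A\In\Gamma\sm(Z_0\cup X)$ such that $A\cup L$ is tileable for every divisible $L\In X$.
\end{lemma}

\begin{proof}
Let $\cF$ and $\mu$ be as in Lemma~\ref{lem:moves}. Let $\cF'$ be the multiset which contains $\mu$ copies of $f$ and $\mu$ copies of $-f$ for each $f\in\cF$.

For each member $f$ of $\cF'$ and each item $\omega$, we choose $|f(\omega)|$ tokens for $\omega$, with the same sign as $f(\omega)$. By Lemma~\ref{lem:moves}(i), the corresponding jobs from Lemma~\ref{lem:token} form a sparse family. So by Lemma~\ref{lem:greedy}, we can make all tokens disjoint from each other and from $Z_0\cup X$, with a sparse union $A_0$. In addition, for each $\omega\in X$ we regard $\{\omega\}$ as a positive token for $\omega$. Altogether, each item has $O(\mu^2)$ tokens.

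We call the following sets \emph{groups}:
\begin{itemize}
\item for each member $f$ of $\cF'$, the union $G_f$ of the tokens chosen for $f$;
\item for each item $\omega$, the union of any positive token and any negative token for $\omega$.
\end{itemize}
Every group is divisible and has at most $2k^3$ items. Moreover, each item of the sparse set $A_0\cup X$ lies in $O(\mu^2)$ groups. Hence the jobs which Lemma~\ref{lem:local} provides for the groups form a sparse family. By Lemma~\ref{lem:greedy}, we obtain a set $A_G$ for each group $G$, such that these sets are disjoint from each other and from $Z_0\cup X\cup A_0$, and their union is sparse. Let $A:=A_0\cup\bigcup_GA_G$.

Now let $L\In X$ be divisible. By Lemma~\ref{lem:moves}(ii), there is a submultiset $\cF_L$ of $\cF'$ such that
\begin{equation}\label{eq:cancel}
L+\sum_{f\in\cF_L}f=0.
\end{equation}
Select the group $G_f$ for each member $f$ of $\cF'$ outside $\cF_L$. The rest of $A_0\cup L$ consists of the tokens chosen for the members of $\cF_L$, and the tokens $\{\omega\}$ with $\omega\in L$. By~\eqref{eq:cancel}, each item has equally many positive and negative tokens among these. Pair them up, and select the resulting groups as well.

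The selected groups partition $A_0\cup L$. Tile $A_G\cup G$ for each selected group $G$, and tile $A_G$ for every other group. This gives a tiling of $A\cup L$.
\end{proof}

\subsection{Approximate decomposition}

The leftover of the approximate decomposition has to be much sparser than the reservoir. We therefore first correct the irregularities caused by setting items aside. This is a form of the regularity boosting in~\cite{GKLO}. For a real function $w$ on the tiles, let $\partial w:=\sum_Qw(Q)Q\in\bR^\Gamma$. This vector is always balanced.

\begin{lemma}\label{lem:inverse}
For every balanced $f\in\bR^\Gamma$ there is a function $w_f$ on the tiles with $\partial w_f=f$ and $\|w_f\|_\infty\le9k\|f\|_\infty/d$.
\end{lemma}

\begin{proof}
For $c\in C$ and $x\in V$, let $g_c(x):=f(c,x)-|C|^{-1}\sum_{B\ni x}f(B)$. Then $|g_c(x)|\le2\|f\|_\infty$, and $\sum_cg_c=0$ because $f$ is balanced. Define
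\[
w_f(Q(c,B)):=\frac{f(B)}{|C|}+\frac1{d-\lambda}\Big(\sum_{y\in B}g_c(y)-\frac\lambda d\sum_{y\in V}g_c(y)\Big).
\]
Summing over $c$ gives $f(B)$. As $H$ is a design, we have
\[
\sum_{B\ni x}\sum_{y\in B}g_c(y)=(d-\lambda)g_c(x)+\lambda\sum_{y\in V}g_c(y).
\]
So summing $w_f(Q(c,B))$ over all $B\ni x$ gives $f(c,x)$. The bound on $\|w_f\|_\infty$ follows from $\lambda n\le kd$ and $\lambda\le d/2$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $Z\In\Gamma$ be $2\xi$-bounded. Suppose that, for each point $x$, the number of blocks and the number of slots in $\Gamma\sm Z$ which touch $x$ differ by at most $dn^{-1/3}$. Then there are disjoint tiles in $\Gamma\sm Z$ such that the set of items of $\Gamma\sm Z$ which they do not cover is $\gamma$-bounded.
\end{lemma}

\begin{proof}
Define $g\in\bR^\Gamma$ to be $0$ on $Z$, to be $1$ on the other blocks, and to be $1+\delta_x$ on the other slots at $x$. Here $\delta_x$ is chosen so that $g$ is balanced. By assumption, $|\delta_x|\le2n^{-1/3}$.

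Call a tile \emph{free} if it avoids $Z$. Let $w_0$ be $1/d$ on free tiles and $0$ on all others. Given $w_i$, let $f_i:=g-\partial w_i$. Obtain $w_{i+1}$ from $w_i$ by adding the function $w_{f_i}$ from Lemma~\ref{lem:inverse} on the free tiles only. Every $f_i$ is balanced and vanishes on $Z$. By Fact~\ref{fact:tiles}, we have $\|f_0\|_\infty\le5k\xi$. For $\omega\notin Z$, the entry $f_{i+1}(\omega)$ is the sum of $w_{f_i}$ over the non-free tiles containing $\omega$. Therefore
\[
\|f_{i+1}\|_\infty\le4k\xi d\cdot9k\|f_i\|_\infty/d\le\|f_i\|_\infty/2.
\]
So the $w_i$ converge to a function $w$ with $\partial w=g$. It vanishes on non-free tiles, and equals $(1\pm90k^2\xi)/d$ on free ones.

Let $\cK$ be the $(k+1)$-uniform hypergraph on $\Gamma\sm Z$ obtained by including each free tile $Q$ independently with probability $\sqrt n\,w(Q)<1$. The expected degrees are $(1\pm2n^{-1/3})\sqrt n$, and the expected codegrees are $O(n^{-1/2})$. By Chernoff's bounds, we can fix $\cK$ such that all degrees are $(1\pm n^{-1/6})\sqrt n$ and $\Delta^c(\cK)\le\log^2n$.

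Apply Theorem~\ref{thm:EGJ} with $\Delta:=(1+n^{-1/6})\sqrt n$ and the following weight functions. For each point and each colour, let $U$ be the set of items of $\Gamma\sm Z$ touching it, and give the tile $Q$ weight $|Q\cap U|\le k$. Since $|U|\ge n/(2k)$, the total weight is at least
\[
(1-n^{-1/6})\sqrt n\,|U|\ge k\Delta^{3/2}.
\]
The resulting matching leaves at most $(\Delta^{-\eps}+2n^{-1/6})|U|\le2n^{-\eps/2}|U|$ items of each set $U$ uncovered. We have $|U|\le3d$ for a point and $|U|\le n$ for a colour. So the uncovered set is $\gamma$-bounded.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:tile}]
\emph{Step 1: Choosing the reservoir.}
Include each item of $\Gamma\sm Z_0$ in $X$ independently with probability $p$. We claim that, with high probability, the following hold:
\begin{enumerate}[label=\rm(X\arabic*)]
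\item $X$ is $3p$-bounded;
\item for each point $x$, the number of blocks and the number of slots in $X$ which touch $x$ differ by at most $dn^{-1/3}$;
\item each $\omega\in\Gamma\sm Z_0$ lies in at least $p^kd/2$ tiles $Q$ with $Q\sm\{\omega\}\In X$.
\end{enumerate}
The first two properties follow from Chernoff's bound, since $\Gamma\sm Z_0$ is balanced. By Fact~\ref{fact:tiles}, the count in (X3) has expectation at least $3p^kd/4$. Each item affects it by at most $\lambda$, and these effects sum to at most $2kd$. So their squares sum to $O(d^2/n)$, and McDiarmid's inequality gives a failure probability of $\exp(-\Omega(p^{2k}n))$. A union bound proves the claim. Fix such a set $X$.

\smallskip
\noindent\emph{Step 2: Covering almost everything.}
Let $A$ be the absorber for $X$ given by Lemma~\ref{lem:absorber}. Taking $L=\emptyset$ shows that $A$ is tileable, and hence divisible. The set $Z:=Z_0\cup X\cup A$ is $2\xi$-bounded. As $\Gamma\sm Z_0$ and $A$ are balanced, (X2) allows us to apply Lemma~\ref{lem:approx} to $Z$. We obtain disjoint tiles which cover $\Gamma\sm Z$, apart from a $\gamma$-bounded set~$Y$.

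\smallskip
\noindent\emph{Step 3: Covering the remaining non-reservoir items.}
For each $\omega\in Y$ in turn, we choose a tile $Q\ni\omega$ with $Q\sm\{\omega\}\In X\sm U$, where $U$ is the set of reservoir items used so far. Call a point heavy if more than $\sqrt\gamma d$ items of $U$ touch it, and call a colour heavy if more than $\sqrt\gamma n$ items of $U$ touch it. We require that the items of $Q$ touch no heavy point or colour, except those touched by~$\omega$.

Since $Y$ is $\gamma$-bounded, this rule keeps $U$ $2\sqrt\gamma$-bounded. Also $|U|\le k|Y|\le k\gamma dn$, so there are $O(\sqrt\gamma n)$ heavy points and $O(\sqrt\gamma d)$ heavy colours. By Fact~\ref{fact:tiles} and since $\lambda n\le kd$, only $O(\sqrt\gamma d)$ tiles containing $\omega$ meet $U$ or violate the rule. As $\sqrt\gamma=n^{-\eps/6}$ and $p^k=n^{-\eps/7}$, (X3) shows that a suitable tile always exists.

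\smallskip
\noindent\emph{Step 4: Final absorption.}
Let $L\In X$ be the set of unused reservoir items. It is obtained from the divisible set $\Gamma\sm Z_0$ by removing $A$ and the tiles chosen in Steps~2 and~3. Hence $L$ is divisible, and so $A\cup L$ is tileable. This completes the tiling of $\Gamma\sm Z_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Let $h:=\lfloor n/k\rfloor$, and let $C$ be a set of $\chi:=\chi_0(H)$ colours. Since $|H|=dn/k$, we have $d\le\chi\le d+O(d/n)$. Moreover, $0\le\chi h-|H|<h\le\chi$. So we can choose $h_c\in\{h-1,h\}$ for each $c\in C$ with $\sum_ch_c=|H|$. Let $r_c:=n-kh_c$. Then $0\le r_c<2k$ and $\sum_cr_c=n(\chi-d)$.

Write down the points in a fixed order $\chi-d$ times over, and cut this sequence into consecutive segments of lengths $r_c$, one for each $c\in C$. Let $Z_0$ consist of the slots $(c,x)$ with $x$ in the segment of $c$. Then $Z_0$ is $O(1/n)$-bounded. The set $\Gamma\sm Z_0$ has $d$ blocks and $d$ slots at every point, and $kh_c$ slots of each colour $c$, so it is divisible. By Theorem~\ref{thm:tile}, it is tileable. As it contains all of $H$, we conclude that $\chi'(H)\le\chi$.
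\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A Steiner system $S(t,k,n)$ with $t\ge2$ is a $2$-$(n,k,\lambda)$ design. So the result follows from Lemma~\ref{lem:random} and Theorem~\ref{thm:det}.
\end{proof}

We close by noting that the proof also allows part of the resolution to be prescribed. Suppose that $k\mid n$, and let $H$ and $\xi$ be as in Theorem~\ref{thm:tile}. Colour some blocks with colours from $[d]$ so that each colour class is a matching of size at most $\xi n/k$, and each point lies in at most $\xi d/2$ coloured blocks. The union $Z_0$ of the corresponding tiles is $\xi$-bounded, and its complement is divisible. So by Theorem~\ref{thm:tile}, this partial colouring extends to a resolution of $H$. In particular, almost all Steiner triple systems of order $n\equiv3\pmod6$ have this extension property.

\end{document}
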